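\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Truncation of long-range Potts and XY ferromagnets\\ up to the critical temperature}
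\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a long-range ferromagnet on $\Z^d$, at any temperature below the critical one, stays magnetized when all sufficiently long couplings are removed. This holds for every $q$-state Potts model if the couplings span at least two dimensions, and for the XY model if they span at least three. Both conditions are optimal, and no decay or lattice symmetry of the couplings is needed beyond translation invariance. The main step is an inequality, uniform in the couplings, by which a weak external field can be traded for a weak nearest-neighbor interaction. It also gives a finite-size criterion for continuous symmetry breaking in the XY model, and the continuity of the critical temperature of the Potts model as a function of the couplings.
\end{abstract}

\noindent{\small\textsl{MSC Class}: 82B20, 82B26, 60K35.\\
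\textsl{Keywords}: Truncation, long-range interaction, Potts model, XY model, Ginibre inequality.}

\tableofcontents

\section{Introduction}

We study ferromagnets on $\Z^d$ whose spins are angles $\varphi_x$ in a closed subgroup $G$ of the circle $\R/2\pi\Z$. The two models, with their pair potentials $V$, are
\begin{align*}
&\text{the $q$-state \textbf{Potts model}, $q\in\{2,3,\dots\}$:} && G=\tfrac{2\pi}{q}\Z/2\pi\Z, && V(t)=\one_{\{t=0\}}=\tfrac1q\textstyle\sum_{k=0}^{q-1}\cos(kt);\\
&\text{the \textbf{XY model}:} && G=\R/2\pi\Z, && V(t)=\cos t.
\end{align*}
We write $v$ for the coefficient of the term $k=1$, so $v=1/q$ for the Potts model and $v=1$ for the XY model. A \textsl{kernel} is a function $J:\Z^d\to[0,\infty)$ with $J(x)=J(-x)$ and $J(0)=0$. It need not be summable. For a finite set $\Lambda\subset\Z^d$ and a field $h\ge0$, let $\av{\cdot}_{\Lambda,J,h}$ be the expectation under the probability measure on $G^\Lambda$ with density
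\begin{equation*}
\frac1{Z_{\Lambda,J,h}}\exp\Big(\sum_{\{x,y\}\subset\Lambda}J(x-y)V(\varphi_x-\varphi_y)+h\sum_{x\in\Lambda}V(\varphi_x)\Big)
\end{equation*}
with respect to the uniform measure. As $\Lambda\uparrow\Z^d$, these states converge to a translation-invariant state $\av{\cdot}_{J,h}$; see Section \ref{sec:ginibre}. The magnetization, the spontaneous magnetization, and the critical inverse temperature are
\begin{equation*}
m(J,h)=\av{\cos\varphi_0}_{J,h},\qquad m^*(J)=\lim_{h\downarrow0}m(J,h),\qquad \beta_c(J)=\inf\{\beta>0:m^*(\beta J)>0\}.
\end{equation*}
For the Potts model with a summable kernel, $m^*(J)$ is the percolation probability of the wired random-cluster measure. Under a constant boundary condition, the spin at the origin agrees with the boundary with probability $\frac1q+\frac{q-1}{q}m^*(J)$; see \cite[Section 2]{ACCN}.

The \textsl{truncation question} is whether order is always produced by a finite part of the interaction. Define
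\begin{equation*}
J_n(x)=J(x)\one_{\{\|x\|\le n\}}.
\end{equation*}
Given $\beta>\beta_c(J)$, is there an $n$ with $m^*(\beta J_n)>0$? For the Potts model with a non-summable kernel, where $\beta_c(J)=0$, this question was studied by Friedli and de Lima \cite{FdL} and by B\"aumler \cite{Bau}. They compare the model with independent percolation. Such a comparison loses a constant factor in $\beta$, so it cannot reach the critical point of a summable kernel. It also says nothing about order in the XY model. In this paper we answer the question for both models and all kernels.

Our only assumption concerns the \textbf{rank} of $J$, which is the dimension of the real linear span of $\{x:J(x)>0\}$. We require that
\begin{equation}\label{eq:rank}
\operatorname{rank}(J)\ge2\ \text{ for the Potts model},\qquad \operatorname{rank}(J)\ge3\ \text{ for the XY model}.
\end{equation}

\subsection{Main results}

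\begin{theorem}\label{thm:trunc}
Consider the Potts or the XY model, and let $J$ be a kernel satisfying \eqref{eq:rank}. Then
\begin{equation}\label{eq:trunc}
\lim_{n\to\infty}\beta_c(J_n)=\beta_c(J).
\end{equation}
Moreover, for every $\beta>0$,
\begin{equation}\label{eq:truncmag}
\sup_{\beta'<\beta}m^*(\beta'J)\le\lim_{n\to\infty}m^*(\beta J_n)\le m^*(\beta J).
\end{equation}
If $\sum_xJ(x)=\infty$, the limit in \eqref{eq:truncmag} equals $1$ for every $\beta>0$.
\end{theorem}

In particular, the truncated magnetizations converge to $m^*(\beta J)$ for all but countably many $\beta$. We deduce Theorem \ref{thm:trunc} from an inequality whose constants do not depend on $J$. Fix linearly independent vectors $u_1,\dots,u_D\in\Z^d$ and define the kernel
\begin{equation*}
I=\one_{\{\pm u_1,\dots,\pm u_D\}}.
\end{equation*}
The basic example is the nearest-neighbor kernel of $\Z^D$.

\begin{theorem}\label{thm:field}
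For every kernel $J$ and every $\eps\in(0,1)$, the inequality
\begin{equation}\label{eq:field}
m^*(J+\eps I)\ge m\big(J,h_0(\eps)\big)-\eps
\end{equation}
holds in each of the following cases.
\begin{enumerate}
\item[(A)] The Potts or XY model with $D=3$, where $h_0(\eps)=10^{-36}v^5\eps^{31}$.
\item[(B)] The Potts model with $D=2$, where $h_0(\eps)>0$ depends only on $q$ and $\eps$.
\end{enumerate}
\end{theorem}

We have not optimized the numbers in part (A). The point of \eqref{eq:field} is that its right-hand side is an increasing limit of finite-volume quantities. So symmetry breaking can be certified in a single finite volume, as percolation can in the theory of Grimmett and Marstrand \cite{GM}. For a finite set $B$, write $M_B=|B|^{-1}\sum_{x\in B}e^{\ii\varphi_x}$.

\begin{corollary}\label{cor:finite}
In either case of Theorem \ref{thm:field}, let $B\subset\Lambda$ be finite sets with $|B|\ge4/(v\eps^2h_0(\eps))$. Then, for every kernel $J$,
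\begin{equation*}
m^*(J+\eps I)\ge\av{|M_B|^2}_{\Lambda,J,0}^{1/2}-2\eps.
\end{equation*}
\end{corollary}

This criterion detects every $\beta>\beta_c$; see the end of Section \ref{sec:three}. It appears to be new even for the nearest-neighbor XY model on $\Z^3$. In Section \ref{sec:cont} we also show that, for the Potts model, $\beta_c$ is continuous in the $\ell^1$ norm on summable kernels of rank at least two, and locally H\"older continuous on those of rank at least three.

\begin{remark}
Condition \eqref{eq:rank} cannot be weakened, even for summable kernels.
\end{remark}

\begin{proof}
If \eqref{eq:rank} fails, the truncated model splits into independent finite-range systems. These have dimension at most one for the Potts model and at most two for the XY model. Hence $\beta_c(J_n)=\infty$ for all $n$, in the second case by the Mermin--Wagner theorem \cite{Mer}. However, $\beta_c(J)<\infty$ for the Potts model with $J(x)=\|x\|^{-3/2}$ on a coordinate line \cite{Dys,ACCN}, and for the XY model with $J(x)=\|x\|^{-3}$ on a coordinate plane \cite{KP}.
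\end{proof}

\subsection{Related work}

For independent percolation, the truncation question is settled. In the non-summable case it was raised by Sidoravicius, Surgailis, and Vares \cite{SSV}. B\"aumler \cite{Bau} solved it for reflection-symmetric kernels in $d\ge3$, and Hartarsky, Severo, and Teixeira \cite{HST} solved it for all kernels of rank at least two. By the comparison used in \cite{FdL,Bau}, these results carry over to non-summable Potts models, so that case of Theorem \ref{thm:trunc} is not new. For summable percolation, special classes of kernels were treated in \cite{MS,Ber,Bau2,MAK}. M\"onch \cite{Mon} recently proved the general statement, on all transitive graphs of superlinear growth, through a finite-size criterion. He builds on the exploration method of Diskin, Easo, Ramanan Radhakrishnan, Sudakov, and Tassion \cite{DERST}, which uses the independence of the edges. We know of no published version of \eqref{eq:trunc} for general summable Potts or XY models, and our proof uses none of these results.

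Order in the three-dimensional XY model at low temperature was proved by Fr\"ohlich, Simon, and Spencer \cite{FSS} using reflection positivity, a property that truncation generally destroys. Other proofs are due to Fr\"ohlich and Spencer \cite{FS}, Kennedy and King \cite{KK}, and Garban and Spencer \cite{GS}. The last one rests on the unpredictable paths of \cite{BPP}, as does \cite{Bau}. All of these proofs require the temperature to be sufficiently low.

Our tools come from the classification of translation-invariant Gibbs states. Lebowitz \cite{Leb} showed that two comparable Ising states with the same energy have the same even correlations. Results of this type for rotators and other abelian models are due to Bricmont, Fontaine, and Landau \cite{BFL}, to Messager, Miracle-Sol\'e, and Pfister \cite{MMP}, and to Pfister \cite{Pfi}. They rest on Ginibre's duplication of variables \cite{Gin}. Lemma \ref{lem:gram} below is a formulation of this classical mechanism, and we claim no novelty for it. Lebowitz's inequality also gives the positivity of the surface tension \cite{LP}, which underlies the slab theorem for the Ising model \cite{Bod} and related results for real-valued spins \cite{GKPPS}. Our contributions are to turn the mechanism into a renormalization of the external field, and to prove the approximate triangle inequality needed in two dimensions. Passing block order from scale to scale with summable losses goes back to Dyson \cite{Dys}, and summable increases of the couplings are familiar from percolation, for instance from \cite{Mon}.

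\paragraph*{Outline of the paper}
Suppose that the magnetization is of order one in a small field $h$. Switching off the field changes the free energy per site by at most $h$. After a small increase of the couplings, it therefore changes the correlation of neighboring spins by $O(h)$. A Cauchy--Schwarz inequality then shows that the two-point function hardly changes up to distances of order $h^{-1/2}$. In three dimensions, a block of this diameter contains about $h^{-3/2}$ spins. They are already ordered relative to each other, so a field of order $h^{3/2}$ aligns the whole block. We have thus replaced $h$ by a much smaller field, and we iterate.

In two dimensions the block contains about $h^{-1}$ spins and nothing is gained, in agreement with the Mermin--Wagner theorem. For the Potts model, we use the finiteness of $G$ to improve the distance $h^{-1/2}$ to $h^{-2/3}$.

Section \ref{sec:tools} contains the correlation estimates. Section \ref{sec:proofs} proves the results stated above, and Section \ref{sec:cont} gives the applications to continuity.

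\subsection{Open problems}

Our proof depends on the spins taking values in an abelian group.

\begin{question}
Does \eqref{eq:trunc} hold for the classical Heisenberg model when $J$ has rank at least three?
\end{question}

For the XY model, Theorem \ref{thm:cont}(A) shows that $\beta_c$ is upper semicontinuous in the kernel. The other direction would follow from a lower bound on $m^*$ just above $\beta_c$ that is locally uniform in the kernel.

\begin{question}
For the XY model, is $\beta_c$ continuous in the $\ell^1$ norm on summable kernels of rank at least three?
\end{question}

\section{Correlation estimates}\label{sec:tools}

A \textsl{charge} is a finitely supported function $A:\Z^d\to\Z$. We write $A\cdot\varphi=\sum_xA(x)\varphi_x$, and $\delta_x$ denotes the unit charge at $x$. For the Potts model, charges matter only modulo $q$.

\subsection{Ginibre's inequality as a scalar product}\label{sec:ginibre}

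Let $\Lambda$ be finite, and let $c$ be a non-negative, finitely supported function on the charges supported in $\Lambda$. Consider the probability measure on $G^\Lambda$ with density proportional to $\exp(\sum_Ac(A)\cos(A\cdot\varphi))$. All our finite-volume states have this form. The measure is invariant under $\varphi\mapsto-\varphi$, so $e^{\ii A\cdot\varphi}$ and $\cos(A\cdot\varphi)$ have the same expectation. We call it the \textsl{correlation} of $A$.

\begin{lemma}\label{lem:gram}
Let $c\ge c'\ge0$, let $\tau$ and $\tau'$ be the corresponding correlations, and put $\Delta=\tau-\tau'$. For every charge $R$, the symmetric matrix
\begin{equation*}
\Gamma_R(A,A')=\tau(R+A+A')\,\tau'(A-A')-\tau(A-A')\,\tau'(R+A+A'),
\end{equation*}
indexed by charges, is positive semidefinite. In particular $\tau\ge\tau'\ge0$, and for all charges $X,Y$,
\begin{equation}\label{eq:cs}
\big|\tau(X)\tau'(Y)-\tau(Y)\tau'(X)\big|^2\le\Delta(X-Y)\,\Delta(X+Y).
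\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde G=\{t\in\R/2\pi\Z:2t\in G\}$. The map $(a,b)\mapsto(a-b,a+b)$ is a continuous homomorphism from $\{(a,b)\in\tilde G^2:a-b\in G\}$ onto $G^2$, so it maps the uniform measure to the uniform measure. Sample $(a,b)\in\tilde G^\Lambda\times\tilde G^\Lambda$ with density proportional to
\begin{equation*}
\prod_{x\in\Lambda}\one_{\{a_x-b_x\in G\}}\exp\Big(\sum_A\big[(c+c')(A)\cos(A\cdot a)\cos(A\cdot b)+(c-c')(A)\sin(A\cdot a)\sin(A\cdot b)\big]\Big).
\end{equation*}
By the addition formula for the cosine, $\varphi=a-b$ and $\varphi'=a+b$ are independent, with the laws defined by $c$ and $c'$. Write each indicator as a sum over the cosets of $G$ in $\tilde G$, and expand the exponential. The density becomes a uniformly convergent sum of terms $f(a)f(b)$ with $f$ real. Hence $\E[F(a)F(b)]\ge0$ for every bounded real function $F$.

Put $X=R+A+A'$ and $Y=A-A'$. Then $X+Y=R+2A$ and $X-Y=R+2A'$, so
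\begin{align*}
\Gamma_R(A,A')&=\E\big[\cos(X\cdot\varphi+Y\cdot\varphi')-\cos(Y\cdot\varphi+X\cdot\varphi')\big]\\
&=2\,\E\big[\sin((R+2A)\cdot a)\,\sin((R+2A')\cdot b)\big].
\end{align*}
Thus $\Gamma_R$ is positive semidefinite. Its diagonal entries are $\Gamma_R(A,A)=\Delta(R+2A)$, which shows that $\tau\ge\tau'$. Applying this to the pair $c'\ge0$ gives $\tau'\ge0$, because the correlations of the uniform measure lie in $\{0,1\}$. Finally, \eqref{eq:cs} is the inequality $\Gamma_R(Y,0)^2\le\Gamma_R(0,0)\Gamma_R(Y,Y)$ for $R=X-Y$.
\end{proof}

By Lemma \ref{lem:gram}, $\av{\cos(A\cdot\varphi)}_{\Lambda,J,h}$ is non-decreasing in $\Lambda$, $J$, and $h$. So the limit state $\av{\cdot}_{J,h}$ exists and is translation invariant. We denote its correlations by $\tau_{J,h}$. Lemma \ref{lem:gram} passes to the limit and applies to $\tau=\tau_{J,h}$ and $\tau'=\tau_{J,0}$. Interchanging two increasing limits gives
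\begin{equation}\label{eq:monconv}
m(J_n,h)\uparrow m(J,h)\quad\text{as }n\to\infty.
\end{equation}
Also, with $\Lambda_N=\{-N,\dots,N\}^d$,
\begin{equation}\label{eq:average}
\lim_{N\to\infty}\frac1{|\Lambda_N|}\sum_{A'}\av{\cos(A'\cdot\varphi)}_{\Lambda_N,J,h}=\tau_{J,h}(A),
\end{equation}
where the sum runs over the translates $A'$ of a charge $A\neq0$ that are supported in $\Lambda_N$. Indeed, each term is at most $\tau_{J,h}(A)$, and for each large fixed $r$, all but $o(|\Lambda_N|)$ of the terms are at least $\av{\cos(A\cdot\varphi)}_{\Lambda_r,J,h}$.

We need a few more standard facts.

\begin{lemma}\label{lem:basic}
Let $h\ge0$, $\tau=\tau_{J,h}$, and $m=m(J,h)$. In both models, $\tau(\delta_x-\delta_y)\ge m^2$. For the Potts model one has, in addition, $\tau(A)\ge m^{|\operatorname{supp}A|}$ and
\begin{equation*}
\tau(k\delta_x)=m,\qquad\tau(k\delta_x-k\delta_y)=\tau(\delta_x-\delta_y)\qquad\text{for }k\not\equiv0\bmod q.
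\end{equation*}
\end{lemma}

\begin{proof}
We argue in finite volume and pass to the limit. For the Potts model, use the random-cluster representation with a ghost vertex for the field \cite{Gri}. The cluster of the ghost receives the spin $0$, and the other clusters receive independent uniform spins. So $\tau(A)$ is the probability that every cluster not containing the ghost has total charge $0$ modulo $q$. This gives the identities. The event occurs if all of $\operatorname{supp}A$ is connected to the ghost, so the lower bounds follow from the FKG inequality.

For the XY model, $\av{\cos\varphi_x}$ is non-decreasing in the coefficient of $\cos\varphi_y$. Differentiating gives $\av{\cos\varphi_x\cos\varphi_y}\ge\av{\cos\varphi_x}\av{\cos\varphi_y}$. Conditionally on all the cosines, the signs of the sines form a ferromagnetic Ising model without field, so $\av{\sin\varphi_x\sin\varphi_y}\ge0$. Add the two inequalities.
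\end{proof}

\subsection{Aligning a block}

For a finitely supported probability measure $\nu$ on $\Z^d$, write $M_\nu=\sum_x\nu(x)e^{\ii\varphi_x}$ and $\|\nu\|_\infty=\max_x\nu(x)$. The next lemma converts order within a large block into magnetization in a small field.

\begin{lemma}\label{lem:align}
For every kernel $J$, all $h\ge0$, and all $h'>0$,
\begin{equation*}
m(J,h+h')\ge\av{|M_\nu|^2}_{J,h}^{1/2}-2\Big(\frac{\|\nu\|_\infty}{vh'}\Big)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
Put $t=vh'/\|\nu\|_\infty$. We may assume $t\ge1$, as the right-hand side is negative otherwise. Fix a finite $\Lambda\supset\operatorname{supp}\nu$, and define
\begin{equation*}
\rho=\av{|M_\nu|^2}_{\Lambda,J,h}^{1/2}\le1,\qquad F(s)=\log\av{e^{s\operatorname{Re}M_\nu}}_{\Lambda,J,h}.
\end{equation*}
Then $F'(s)$ is the mean of $\operatorname{Re}M_\nu$ after the terms $s\nu(x)\cos\varphi_x$ have been added to the exponent of the density. For $0\le s\le t$ we have $s\nu(x)\le vh'$, so Lemma \ref{lem:gram} gives $F'(s)\le m(J,h+h')$. Hence $F(t)\le t\,m(J,h+h')$.

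For a lower bound, expand $e^{t\operatorname{Re}M_\nu}=\sum_{j,k\ge0}(t/2)^{j+k}M_\nu^j\overline{M}_\nu^k/(j!\,k!)$. Every term has non-negative expectation, since all correlations are non-negative. Keeping the terms with $j=k$ and using Jensen's inequality, we get
\begin{equation*}
e^{F(t)}\ge\sum_{j\ge0}\frac{(t\rho/2)^{2j}}{(j!)^2}=\frac1\pi\int_0^\pi e^{t\rho\cos s}\,\mathrm ds\ge\frac{e^{t\rho-1/2}}{\pi\sqrt t}.
\end{equation*}
In the last step we restricted the integral to $s\le t^{-1/2}$. As $\frac12+\log(\pi\sqrt t)\le2\sqrt t$ for $t\ge1$, it follows that $m(J,h+h')\ge\rho-2t^{-1/2}$. Now let $\Lambda\uparrow\Z^d$.
\end{proof}

\subsection{The effect of the field on neighboring spins}

For a kernel $K$ and $h>0$, define
\begin{equation*}
\kappa(K,h)=\max_{1\le i\le D}\big[\tau_{K,h}(\delta_0-\delta_{u_i})-\tau_{K,0}(\delta_0-\delta_{u_i})\big].
\end{equation*}

\begin{lemma}\label{lem:energy}
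For every kernel $J$ and all $h,\eta>0$, there is $t\in[0,\eta]$ with $\kappa(J+tI,h)\le h/(v\eta)$.
\end{lemma}

\begin{proof}
Let
\begin{equation*}
F(t)=\log\frac{Z_{\Lambda_N,J+tI,h}}{Z_{\Lambda_N,J+tI,0}}=\log\Big\langle\exp\Big(h\sum_{x\in\Lambda_N}V(\varphi_x)\Big)\Big\rangle_{\Lambda_N,J+tI,0}.
\end{equation*}
We have $F(t)\le h|\Lambda_N|$ because $V\le1$, and $F(t)\ge0$ by Jensen's inequality. So $\int_0^\eta F'(t)\,\mathrm dt\le h|\Lambda_N|$. Divide by $|\Lambda_N|$ and let $N\to\infty$. By \eqref{eq:average} and bounded convergence,
\begin{equation*}
\int_0^\eta\sum_{i=1}^D\Big[\av{V(\varphi_0-\varphi_{u_i})}_{J+tI,h}-\av{V(\varphi_0-\varphi_{u_i})}_{J+tI,0}\Big]\,\mathrm dt\le h.
\end{equation*}
Each cosine in the expansion of $V$ contributes a non-negative amount to each bracket. Thus the integrand is at least $v\kappa(J+tI,h)$, which proves the lemma.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

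We first deduce Theorem \ref{thm:trunc} and Corollary \ref{cor:finite} from Theorem \ref{thm:field}. After fixing notation in Section \ref{sec:setup}, we prove part (A) of Theorem \ref{thm:field} in Section \ref{sec:three}, and part (B) in Sections \ref{sec:two} and \ref{sec:triangle}.

\subsection{Proof of Theorem \ref{thm:trunc} and Corollary \ref{cor:finite}}

\begin{proof}[Proof of Theorem \ref{thm:trunc} assuming Theorem \ref{thm:field}]
Let $D=2$ for the Potts model and $D=3$ for the XY model. By \eqref{eq:rank}, we can choose $u_1,\dots,u_D$ in the support of $J$. Let $0<\beta'<\beta$. For all small $\eps$ and large $n$ we have $\beta J_n\ge\beta'J_n+\eps I$. Therefore \eqref{eq:field} and \eqref{eq:monconv} give
\begin{equation*}
\lim_{n\to\infty}m^*(\beta J_n)\ge\lim_{n\to\infty}m(\beta'J_n,h_0(\eps))-\eps=m(\beta'J,h_0(\eps))-\eps\ge m^*(\beta'J)-\eps.
\end{equation*}
Letting $\eps\downarrow0$ proves the first inequality in \eqref{eq:truncmag}. The second is monotonicity, and \eqref{eq:trunc} follows from \eqref{eq:truncmag}.

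For the last assertion, it suffices to show that $m(J,h)=1$ for every non-summable kernel $J$ and every $h>0$. Let $K=\min(J_n,1)$, $W=\sum_xK(x)$, and $\nu=K/W$. Then $W\to\infty$ as $n\to\infty$, and $\|\nu\|_\infty\le1/W$. Put
\begin{equation*}
U=\sum_{\{x,y\}\subset\Lambda}K(x-y)\big(1-V(\varphi_x-\varphi_y)\big),\qquad F(s)=\log\int e^{-sU}\,\mathrm d\varphi,
\end{equation*}
where $\mathrm d\varphi$ is the uniform probability measure on $G^\Lambda$. Since $F$ is convex and $F(0)=0$, we have $\av{U}_{\Lambda,K,0}=-F'(1)\le-F(1)$. For the Potts model, restricting the integral to $\varphi\equiv0$ gives $-F(1)\le|\Lambda|\log q$. For the XY model, restricting it to $\max_x|\varphi_x|\le W^{-1/2}$ gives $-F(1)\le|\Lambda|(1+\log(\pi\sqrt W))$. Using \eqref{eq:average} and $1-\cos\le2(1-V)$, we obtain
\begin{equation*}
\av{|M_\nu|^2}_{K,0}^{1/2}\ge\sum_x\nu(x)\av{\cos(\varphi_x-\varphi_0)}_{K,0}\ge1-O\Big(\frac{\log W}{W}\Big).
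\end{equation*}
By Lemma \ref{lem:align}, $m(J,h)\ge m(K,h)\to1$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite} assuming Theorem \ref{thm:field}]
Apply Lemma \ref{lem:align} with $\nu$ uniform on $B$, $h=0$, and $h'=h_0(\eps)$. With monotonicity in $\Lambda$, this gives $m(J,h_0(\eps))\ge\av{|M_B|^2}_{\Lambda,J,0}^{1/2}-\eps$. Now use \eqref{eq:field}.
\end{proof}

\subsection{The general setup}\label{sec:setup}

Let $\LL$ be the lattice generated by $u_1,\dots,u_D$, with the norm $|\sum_in_iu_i|=\sum_i|n_i|$. Points of $\LL$ at distance one are called neighbors. The block
\begin{equation*}
B_L=\Big\{\sum_in_iu_i:n_i\in\{0,\dots,L-1\}\Big\}
\end{equation*}
has $L^D$ points and diameter $D(L-1)$.

Whenever a kernel $K$ and a field $h>0$ have been fixed, we abbreviate
\begin{equation*}
\tau=\tau_{K,h},\qquad\tau'=\tau_{K,0},\qquad m=m(K,h),\qquad\kappa=\kappa(K,h).
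\end{equation*}
For a charge $A$ with $\tau(A)>0$, let
\begin{equation*}
g(A)=1-\frac{\tau'(A)}{\tau(A)}\in[0,1]
\end{equation*}
be the fraction of the correlation that is lost when the field is switched off. We write $g(x,y)=g(\delta_x-\delta_y)$, so that $g(x,x)=0$. If $X-Y=\delta_x-\delta_y$ for two neighbors $x$ and $y$, then \eqref{eq:cs} gives
\begin{equation}\label{eq:move}
|g(X)-g(Y)|\le\frac{\sqrt{\kappa\,\Delta(X+Y)}}{\tau(X)\tau(Y)}.
\end{equation}

\begin{lemma}\label{lem:step}
If $g(x,y)\le s$ for all $x,y\in B_L$, then for every $h'>0$,
\begin{equation*}
m(K,h')\ge m-sm-2(vh'L^D)^{-1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume $s\le1$. By Lemma \ref{lem:basic}, $\tau'(\delta_x-\delta_y)\ge(1-s)m^2\ge(1-s)^2m^2$ for $x,y\in B_L$. So $\av{|M_{B_L}|^2}_{K,0}^{1/2}\ge(1-s)m$, and Lemma \ref{lem:align} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:field}: three dimensions}\label{sec:three}

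\begin{proof}[Proof of Theorem \ref{thm:field}(A)]
Apply \eqref{eq:move} with $X=\delta_x-\delta_z$ and $Y=\delta_y-\delta_z$. As $\Delta\le1$ and $\tau(X),\tau(Y)\ge m^2$, we get $|g(x,z)-g(y,z)|\le\sqrt\kappa/m^4$ for neighbors $x,y$. Summing along a shortest path yields
\begin{equation}\label{eq:chain}
g(x,y)\le|x-y|\,\frac{\sqrt\kappa}{m^4}\qquad\text{for all }x,y\in\LL.
\end{equation}

Put $\sigma=2^{-43}v^2$ and $H(\eta)=v\sigma^2\eta^{31}$. We claim that for every kernel $J$ and every $\eta\in(0,1)$,
\begin{equation}\label{eq:onestep}
m\big(J+\eta I,H(\eta/2)\big)\ge m\big(J,H(\eta)\big)-\eta.
\end{equation}
We may assume that $m(J,H(\eta))\ge\eta$. Take $h=H(\eta)$, and let $K=J+tI$ be given by Lemma \ref{lem:energy}. Then $m\ge m(J,H(\eta))\ge\eta$ and $\sqrt\kappa\le\sigma\eta^{15}$. Let $L=\lceil1/(6\sigma\eta^{11})\rceil$. By \eqref{eq:chain}, Lemma \ref{lem:step} applies with $s=3(L-1)\sqrt\kappa/m^4$. For $h'=H(\eta/2)$, we have
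\begin{equation*}
sm\le\frac1{2\sigma\eta^{11}}\cdot\frac{\sigma\eta^{15}}{\eta^3}=\frac\eta2,\qquad
vh'L^3\ge\frac{v^2}{216\cdot2^{31}\sigma\eta^2}=\frac{2^{12}}{216\,\eta^2}\ge\frac{16}{\eta^2}.
\end{equation*}
Hence $m(K,h')\ge m-\eta$. Since $K\le J+\eta I$, this proves \eqref{eq:onestep}.

Now apply \eqref{eq:onestep} successively with $\eta=\eps/2,\eps/4,\dots$, each time to the kernel produced by the previous step. These numbers sum to $\eps$, so
\begin{equation*}
m\big(J+\eps I,H(2^{-n}\eps)\big)\ge m\big(J,H(\eps/2)\big)-\eps\qquad\text{for all }n\ge1.
\end{equation*}
Let $n\to\infty$, and note that $H(\eps/2)=2^{-117}v^5\eps^{31}\ge10^{-36}v^5\eps^{31}$.
\end{proof}

We can now explain why Corollary \ref{cor:finite} is sharp. Inequality \eqref{eq:chain} holds for every $D$. Combining it with Lemma \ref{lem:energy} and letting $h\downarrow0$ shows that $\tau_{J+\eta I,0}(\delta_x-\delta_y)\ge m^*(J)^2$ for all $x,y\in\LL$ and $\eta>0$. Suppose that the $u_i$ lie in the support of $J$ and that $\beta_c(J)<\beta''<\beta'<\beta$. Then $\av{|M_{B_L}|^2}_{\beta'J,0}\ge m^*(\beta''J)^2>0$ for every $L$. So the corollary, applied to $\beta'J$ with small $\eps$, large $L$, and then large $\Lambda$, certifies that $m^*(\beta J)>0$.

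\subsection{Proof of Theorem \ref{thm:field}: two dimensions}\label{sec:two}

In this section and the next, we consider the Potts model with $D=2$. The following proposition improves \eqref{eq:chain}, provided that the average spin in some fixed block is concentrated. We prove it in Section \ref{sec:triangle}.

\begin{proposition}\label{prop:chain}
Let $\theta\in(0,1)$ and $r\in\N$, and put $\alpha=\theta^{15}/(110q^2)$. There is a constant $C=C(q,\theta,r)>0$ with the following property. If $K$ and $h>0$ satisfy
\begin{equation}\label{eq:hyp}
m\ge\theta\qquad\text{and}\qquad\av{|M_{B_r}|^2}_{K,h}\le m^2+\alpha^2,
\end{equation}
then $g(x,y)\le C\kappa\,|x-y|^{3/2}$ for all $x,y\in\LL$.
\end{proposition}

It leads to a conditional version of \eqref{eq:onestep}.

\begin{claim}\label{claim:step}
There is $c=c(q,\theta,r)>0$ such that $H_r(\eta)=c\eta^{14}$ has the following property. Let $J$ be a kernel and let $\eta\in(0,1)$. If \eqref{eq:hyp} holds for $h=H_r(\eta)$ and all $K=J+tI$ with $t\in[0,\eta]$, then
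\begin{equation*}
m\big(J+\eta I,H_r(\eta/2)\big)\ge m\big(J,H_r(\eta)\big)-\eta.
\end{equation*}
\end{claim}

\begin{proof}
By Lemma \ref{lem:energy}, one of these kernels $K$ satisfies $\kappa\le c\eta^{13}/v$. Put $b=\frac12(v/(2Cc))^{2/3}$ and $L=\lceil b\eta^{-8}\rceil$. For $x,y\in B_L$ we have $|x-y|\le2b\eta^{-8}$, so Proposition \ref{prop:chain} gives $g(x,y)\le\eta/2$. Further,
\begin{equation*}
vH_r(\eta/2)L^2\ge2^{-14}v\,cb^2\eta^{-2}.
\end{equation*}
Since $cb^2$ is proportional to $c^{-1/3}$, we can choose $c$ so small that this is at least $16\eta^{-2}$. The claim now follows from Lemma \ref{lem:step}.
\end{proof}

It remains to ensure \eqref{eq:hyp} at every step of the iteration. We do so by working in a window of parameters in which the magnetization is almost constant.

\begin{proof}[Proof of Theorem \ref{thm:field}(B)]
Put $\theta=\eps/2$, let $\alpha$ be as in Proposition \ref{prop:chain}, and let $N=\lceil6/\alpha^2\rceil$. We define fields $h_0<h_1<\dots<h_N=1$ by downward induction. Given $h_{i+1}$, choose first $r_i\in\N$ and then $\eta_i\in(0,\eps/(2N)]$ such that
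\begin{equation}\label{eq:choice}
2\big(vr_i^2h_{i+1}/2\big)^{-1/2}\le\frac1N\qquad\text{and}\qquad h_i:=H_{r_i}(\eta_i)\le\frac{h_{i+1}}2.
\end{equation}
These choices depend only on $q$ and $\eps$. We prove \eqref{eq:field} with $h_0(\eps)=h_0$.

Let $J$ be a kernel, and put $m_i=m(J+\frac{i\eps}NI,h_i)$. We may assume that $m_0\ge\eps$. Since $m_0\le m_1\le\dots\le m_N\le1$, there is $i<N$ with $m_{i+1}\le m_i+1/N$. Fix such an $i$, and define
\begin{equation*}
r=r_i,\qquad s_n=2^{-n}\eta_i,\qquad S_n=s_0+\dots+s_{n-1}\le\frac\eps N,\qquad J^{(n)}=J+\Big(\frac{i\eps}N+S_n\Big)I.
\end{equation*}
We show by induction that
\begin{equation}\label{eq:induction}
m\big(J^{(n)},H_r(s_n)\big)\ge m_i-S_n\qquad\text{for all }n\ge0.
\end{equation}
For $n=0$ this is an equality. Assume that it holds for $n$. Let $h=H_r(s_n)$ and $K=J^{(n)}+tI$ with $t\in[0,s_n]$. Then $m=m(K,h)\ge m_i-\eps/N\ge\theta$. Moreover, $K\le J+\frac{(i+1)\eps}NI$ and $h\le h_{i+1}/2$. So Lemma \ref{lem:align} with $h'=h_{i+1}/2$, together with \eqref{eq:choice}, gives
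\begin{equation*}
\av{|M_{B_r}|^2}_{K,h}^{1/2}\le m(K,h_{i+1})+\frac1N\le m_{i+1}+\frac1N\le m+\frac3N.
\end{equation*}
The left-hand side and $m$ are both at most one, so $\av{|M_{B_r}|^2}_{K,h}-m^2\le6/N\le\alpha^2$. Thus \eqref{eq:hyp} holds, and Claim \ref{claim:step} gives \eqref{eq:induction} for $n+1$.

By \eqref{eq:induction}, $m(J+\eps I,H_r(s_n))\ge m_0-\eps$ for all $n$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\subsection{An approximate triangle inequality}\label{sec:triangle}

Proposition \ref{prop:chain} follows from the next lemma. The idea is that, on large scales, $g$ behaves like the characteristic exponent of a random walk on a finite group. Such a walk can only move by jumps, and a jump that separates $x_1$ from $x_3$ must separate one of them from $x_2$.

\begin{lemma}\label{lem:triangle}
There is $C'=C'(q,\theta,r)$ such that, under \eqref{eq:hyp}, all $x_1,x_2,x_3\in\LL$ satisfy
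\begin{equation*}
g(x_1,x_3)\le\tfrac54\big(g(x_1,x_2)+g(x_2,x_3)\big)+C'\kappa.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:chain} assuming Lemma \ref{lem:triangle}]
Let $a_n$ be the maximum of $g(x,y)$ over $x,y\in\LL$ with $|x-y|\le2^n$. Then $a_0\le\kappa/\theta^2$. Splitting a shortest path in the middle gives $a_{n+1}\le\frac52a_n+C'\kappa$. By induction, $a_n+C'\kappa\le(5/2)^n(\theta^{-2}+C')\kappa$. The proposition follows because $5/2\le2^{3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:triangle}]
All charges are taken modulo $q$, and the constants $C_1,C_2,C_3$ depend only on $q$, $\theta$, and $r$. Let $S$ be the union of the three blocks $x_i+B_r$, which may overlap. Let
\begin{equation*}
\cK=\{k\in(\Z/q\Z)^3:k_1+k_2+k_3=0\}.
\end{equation*}
We say that a charge has \textsl{type} $k\in\cK$ if it can be written as $A_1+A_2+A_3$, where $A_i$ is supported in $x_i+B_r$ and has total charge $k_i$. A charge has at least one type if and only if it is supported in $S$ and has total charge zero. Let $\gamma$ be the maximum of $g$ over all such charges. For $k\in\cK$ and $y=(y_1,y_2,y_3)\in B_r^3$, define
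\begin{equation*}
A_{k,y}=\sum_{i=1}^3k_i\delta_{x_i+y_i},\qquad g_0(k)=g(A_{k,0}),\qquad\gamma_0=\max_{k\in\cK}g_0(k).
\end{equation*}
The function $g_0$ is even, and $g_0(0)=0$.

\medskip\noindent\textbf{Step 1: $g$ depends almost only on the type.}
A charge $A$ of type $k$ can be turned into $A_{k,0}$ by at most $6qr^3$ moves, each of which shifts one unit of charge to a neighbor within one of the blocks. Let $X$ and $Y$ be the charges before and after a move. Both have correlation at least $\theta^{3r^2}$, by Lemma \ref{lem:basic}. The charge $X+Y$ has type $2k$, so $\Delta(X+Y)\le g(X+Y)\le\gamma$. Summing \eqref{eq:move} over the moves gives
\begin{equation*}
|g(A)-g_0(k)|\le C_1\sqrt{\kappa\gamma}.
\end{equation*}
In particular $\gamma\le\gamma_0+C_1\sqrt{\kappa\gamma}$, which implies $\gamma\le2\gamma_0+C_1^2\kappa$. As $C_1\sqrt{\kappa\gamma}\le\alpha\gamma/2+C_1^2\kappa/(2\alpha)$, we conclude that
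\begin{equation}\label{eq:type}
|g(A)-g_0(k)|\le E:=\alpha\gamma_0+C_2\kappa\qquad\text{for every $A$ of type $k$}.
\end{equation}

\medskip\noindent\textbf{Step 2: averaging over the blocks.}
Fix $j\in\cK$, and consider the symmetric matrix
\begin{equation*}
Q_j(k,l)=g_0(j+k+l)-g_0(k-l),\qquad k,l\in\cK.
\end{equation*}
We show that its entries differ by at most $E':=11\theta^{-15}E$ from those of a positive semidefinite matrix.

Put $R=A_{j,0}$. Let $\bar\Gamma(k,l)$ be the average of $\Gamma_R(A_{k,y},A_{l,z})$ over $y,z\in B_r^3$. By Lemma \ref{lem:gram}, the matrix $\bar\Gamma$ is positive semidefinite. With $A=A_{k,y}$ and $A'=A_{l,z}$, we have
\begin{equation*}
\Gamma_R(A,A')=\tau(R+A+A')\,\tau(A-A')\,\big[g(R+A+A')-g(A-A')\big].
\end{equation*}
By \eqref{eq:type}, the bracket is within $2E$ of $Q_j(k,l)$. Hence
\begin{equation}\label{eq:gammabar}
|\bar\Gamma(k,l)-T(k,l)Q_j(k,l)|\le2E,
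\end{equation}
where $T(k,l)$ is the average of $\tau(R+A+A')\tau(A-A')$ over $y$ and $z$.

To estimate $T$, let $\varphi$ and $\psi$ be independent samples of $\av{\cdot}_{K,h}$, and put
\begin{equation*}
U_i^\pm(n)=r^{-2}\sum_{x\in x_i+B_r}e^{\ii n(\varphi_x\pm\psi_x)}.
\end{equation*}
Then
\begin{equation*}
T(k,l)=\E\Big[e^{\ii R\cdot\varphi}\prod_{i=1}^3U_i^+(k_i)\,U_i^-(l_i)\Big].
\end{equation*}
All factors have modulus at most one, and $U_i^\pm(0)=1$. For $n\ne0$, Lemma \ref{lem:basic} shows that $U_i^\pm(n)$ has mean $m^2$ and variance
\begin{equation*}
r^{-4}\sum_{x,x'\in B_r}\big(\tau(\delta_x-\delta_{x'})^2-m^4\big)\le2r^{-4}\sum_{x,x'\in B_r}\big(\tau(\delta_x-\delta_{x'})-m^2\big)\le2\alpha^2.
\end{equation*}
Here we used $m^2\le\tau(\delta_x-\delta_{x'})\le1$ and then \eqref{eq:hyp}. Replacing the six block averages by their means, one at a time, gives
\begin{equation*}
|T(k,l)-\tau(R)w_kw_l|\le6\sqrt2\,\alpha\le9\alpha,\qquad\text{where }w_k=m^{2|\{i:k_i\ne0\}|}.
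\end{equation*}
Since $|Q_j(k,l)|\le\gamma_0$, this and \eqref{eq:gammabar} imply
\begin{equation*}
|\bar\Gamma(k,l)-\tau(R)w_kw_lQ_j(k,l)|\le2E+9\alpha\gamma_0\le11E.
\end{equation*}
Finally, $\tau(R)\ge\theta^3$ and $w_k,w_l\ge\theta^6$. So the positive semidefinite matrix with entries $\bar\Gamma(k,l)/(\tau(R)w_kw_l)$ is entrywise within $E'$ of $Q_j$, as claimed. Because $|\cK|=q^2$, every eigenvalue of $Q_j$ is at least $-q^2E'$.

\medskip\noindent\textbf{Step 3: an approximate L\'evy--Khintchine formula.}
The characters of $\cK$ are the maps $k\mapsto e^{\ii k\cdot t}$ with $t\in\cT=\{t\in G^3:t_2=0\}$. Put $\mu(t)=-q^{-2}\sum_{k\in\cK}g_0(k)\cos(k\cdot t)$. As $g_0$ is even and vanishes at $0$, Fourier inversion gives
\begin{equation}\label{eq:levy}
g_0(k)=\sum_{t\in\cT\setminus\{0\}}\mu(t)\big(1-\cos(k\cdot t)\big).
\end{equation}
We claim that
\begin{equation}\label{eq:mu}
\mu(t)\ge-E'/2\qquad\text{for all }t\in\cT\setminus\{0\}.
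\end{equation}
Given $t\ne0$, choose $j\in\cK$ with $j\cdot t\ne0$ in $\R/2\pi\Z$, and an angle $s$ with $2s=j\cdot t$. The function $f(k)=\sin(k\cdot t+s)$ satisfies $f(0)\ne0$ and $f(-j-l)=-f(l)$. It is a linear combination of the characters indexed by $t$ and $-t$, so
\begin{equation*}
\sum_{l\in\cK}g_0(k-l)f(l)=-q^2\mu(t)f(k).
\end{equation*}
Substituting $l\mapsto-j-l$ in this identity gives $\sum_lg_0(j+k+l)f(l)=q^2\mu(t)f(k)$. Hence $Q_jf=2q^2\mu(t)f$, and \eqref{eq:mu} follows from Step 2.

\medskip\noindent\textbf{Step 4: conclusion.}
Let $a,b\in\{1,2,3\}$ be distinct. Average \eqref{eq:levy} over the $q$ elements of $\cK$ whose only possibly non-zero coordinates are $k_a$ and $k_b$. By Lemma \ref{lem:basic}, applied to both $\tau$ and $\tau'$, this gives
\begin{equation}\label{eq:cut}
\Big(1-\frac1q\Big)g(x_a,x_b)=\sum_{t\in\cT\setminus\{0\}}\mu(t)\one_{\{t_a\ne t_b\}}.
\end{equation}
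Let $P=\sum_{t\in\cT\setminus\{0\}}\max(\mu(t),0)$. Then $(1-\frac1q)g(x_1,x_3)\le P$ by \eqref{eq:cut}, and $\gamma_0\le2P$ by \eqref{eq:levy}. For every $t\in\cT\setminus\{0\}$, the number $\one_{\{t_1\ne t_2\}}+\one_{\{t_2\ne t_3\}}$ is $1$ or $2$. So \eqref{eq:cut} and \eqref{eq:mu} give
\begin{equation*}
P\le\Big(1-\frac1q\Big)\big(g(x_1,x_2)+g(x_2,x_3)\big)+q^2E'.
\end{equation*}
By the choice of $\alpha$,
\begin{equation*}
q^2E'=11q^2\theta^{-15}(\alpha\gamma_0+C_2\kappa)=\frac{\gamma_0}{10}+C_3\kappa\le\frac P5+C_3\kappa.
\end{equation*}
Combining these bounds, we obtain
\begin{equation*}
\frac45\Big(1-\frac1q\Big)g(x_1,x_3)\le\frac45P\le\Big(1-\frac1q\Big)\big(g(x_1,x_2)+g(x_2,x_3)\big)+C_3\kappa.
\end{equation*}
This proves the lemma with $C'=\frac52C_3$.
\end{proof}

\section{Applications to continuity in the kernel}\label{sec:cont}

Since Theorem \ref{thm:field} is uniform in $J$, it controls all small perturbations of a kernel. Write $\|J\|_1=\sum_x|J(x)|$. The continuity statement in part (B) below is the Potts counterpart of \cite[Corollary A.1]{Mon}.

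\begin{theorem}\label{thm:cont}
\begin{enumerate}
\item[(A)] In either case of Theorem \ref{thm:field}, let $J$ and $J'$ be summable kernels with $\|J-J'\|_1\le\eps h_0(\eps)/2$. Then
\begin{equation*}
m^*(J'+\eps I)\ge m^*(J)-2\eps.
\end{equation*}
\item[(B)] For the Potts model, $\beta_c$ is continuous in the $\ell^1$ norm at every summable kernel of rank at least two. Near every summable kernel $J$ of rank at least three, it is H\"older continuous with exponent $1/32$. In particular, for such $J$ there is $C=C(q,J)$ such that, for all large $n$,
\begin{equation*}
0\le\beta_c(J_n)-\beta_c(J)\le C\Big(\sum_{\|x\|>n}J(x)\Big)^{1/32}.
\end{equation*}
\end{enumerate}
\end{theorem}

For part (B) we use the following lower bound of Hutchcroft \cite[Theorem 1.5]{Hut}. It is stated there for the percolation probability of the random-cluster model on an infinite transitive weighted graph.

\begin{proposition}\label{prop:hut}
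For the Potts model with a summable kernel $J$, and every $\beta>\beta_c(J)$,
\begin{equation*}
m^*(\beta J)\ge\frac{\beta-\beta_c(J)}{2\max_{x:J(x)>0}\big[(e^{\beta J(x)}-1)/J(x)\big]+\beta-\beta_c(J)}.
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
(A) Put $h=h_0(\eps)$. As $|V|\le1$, we have $|\log Z_{\Lambda,J,s}-\log Z_{\Lambda,J',s}|\le\frac12|\Lambda|\,\|J-J'\|_1$ for every $s\ge0$. Using this at $s=0$ and $s=h$, and then \eqref{eq:average}, we get
\begin{equation*}
\int_0^h\big(\av{V(\varphi_0)}_{J,s}-\av{V(\varphi_0)}_{J',s}\big)\,\mathrm ds\le\|J-J'\|_1.
\end{equation*}
The mean of $V(\varphi_0)$ is an affine function of the magnetization. Its slope is $1$ for the XY model and, by Lemma \ref{lem:basic}, $1-\frac1q\ge\frac12$ for the Potts model. For $s\in(0,h]$ we have $m(J,s)\ge m^*(J)$ and $m(J',s)\le m(J',h)$. Therefore
\begin{equation*}
m(J',h)\ge m^*(J)-\frac{2\|J-J'\|_1}h\ge m^*(J)-\eps.
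\end{equation*}
Now apply \eqref{eq:field} to $J'$.

(B) Fix a summable kernel of rank at least $D\in\{2,3\}$, and choose $u_1,\dots,u_D$ in its support. On a small $\ell^1$ ball $\mathcal U$ around it, the kernels are uniformly bounded and satisfy $J\ge aI$ for some $a>0$. So $\beta_c(J)\le\beta_c(aI)<\infty$ on $\mathcal U$, by the Peierls argument. By Proposition \ref{prop:hut}, there is $c\in(0,1)$ such that
\begin{equation*}
m^*\big((\beta_c(J)+s)J\big)\ge3cs\qquad\text{for all }J\in\mathcal U\text{ and }s\in(0,1).
\end{equation*}
Let $s\in(0,1)$ and $\eps=cs$, and suppose that $J,J'\in\mathcal U$ satisfy
\begin{equation}\label{eq:close}
\big(\beta_c(aI)+1\big)\|J-J'\|_1\le\eps h_0(\eps)/2.
\end{equation}
Put $\beta=\beta_c(J)+s$. Part (A), applied to $\beta J$ and $\beta J'$, gives
\begin{equation*}
m^*\big((\beta+\eps/a)J'\big)\ge m^*(\beta J'+\eps I)\ge3cs-2\eps>0.
\end{equation*}
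Thus $\beta_c(J')\le\beta_c(J)+(1+c/a)s$, and the same holds with $J$ and $J'$ exchanged. This proves continuity. For $D=3$, the right-hand side of \eqref{eq:close} is a constant times $s^{32}$, which gives the H\"older bound.
\end{proof}

\end{document}
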